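\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\one{\mathbf{1}}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}

\begin{document}

\title[Spreading shapes in space-time random ignition media]{Spreading shapes in local and nonlocal equations with space-time random ignition nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study reaction-diffusion equations, with classical or nonlocal dispersal, whose ignition nonlinearity is an arbitrary local function of independent noise in space and time. We prove that in every dimension, solutions with large enough compactly supported data converge after hyperbolic scaling to the characteristic function of a deterministic convex set. When this set has no corners, in particular in isotropic media, the equation homogenizes to a Huygens principle. Earlier results of this kind in dimension at least two concern time independent media and rest on bounds for the interface width. We use no such bound. Instead, we show that hot spots running ahead of the burnt region could release only a summable amount of heat over dyadic scales, and we deduce from a variance inequality that so little heat cannot sustain them.
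\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The reaction-diffusion equation
\begin{equation}\label{eqn-classical}
u_t=\Delta u+f(t,x,u),
\end{equation}
with $f$ vanishing below a positive ignition temperature, is the basic scalar model of combustion. The central question about it is whether the burnt state $1$ invades the cold state $0$ at a definite speed, across an interface that is thin compared with the distance traveled. For homogeneous and periodic media, see \cite{ArWe78,BeHa02,GHR26,We02}. In one dimension, transition fronts exist in general space heterogeneous media (see \cite{MRS10,NoRy09,Zl13}) and in general time heterogeneous media (see \cite{ShSh-local,Zl17b}), and their speed is deterministic when the medium is stationary ergodic.

If heat or individuals move by jumps, \eqref{eqn-classical} is replaced by
\begin{equation}\label{eqn-nonlocal}
u_t=J\ast u-u+f(t,x,u).
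\end{equation}
For $f=f(t,u)$ of ignition type on the line, W.~Shen and Z.~Shen constructed transition fronts of \eqref{eqn-nonlocal} in \cite{ShSh} and studied their regularity and stability in \cite{ShSh-stab}. They noted in \cite{ShSh} that front propagation in media depending on both space and time was largely an open subject, even for \eqref{eqn-classical}.

Less is known for random media in several dimensions. KPP nonlinearities can be treated through their linearization, including time dependent ones (see \cite{LiSo05,NoXi09,ZhZl-KPP}). For ignition nonlinearities, the closest results concern \eqref{eqn-classical} with $f$ independent of time and dimension $d\le3$. In that setting Lin and Zlato\v{s} \cite{LiZl19} obtained a deterministic spreading shape in stationary ergodic media, and homogenization when the shape has no corners. Zhang and Zlato\v{s} \cite{ZhZl22,ZhZl24} removed the condition on corners for media with a finite range of dependence.

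These works rely on a deterministic bound for the interface width, as does \cite{ShSh}. Zlato\v{s} \cite{Zl17a} proved such a bound for $d\le3$, using solutions that increase in time. He also showed that it fails for $d\ge4$, where intermediate temperatures can run far ahead of the burnt region. If $f$ depends on time, the monotonicity is lost, and the danger is present already in the plane: a small moving patch of high reactivity may carry a hot spot along without igniting its surroundings. Independence at large distances does not prevent such patches from forming infinitely long paths.

In this paper we treat both kinds of dispersal, in any dimension $d\ge1$, and consider
\begin{equation}\label{main-eqn}
u_t=\cL u+f(t,x,u,\om),\quad (t,x)\in\R\times\R^d.
\end{equation}
We write $B_r(x)$ for balls, $B_r=B_r(0)$ and $Q_r=[-r,r]\times\overline{B_r}$. The dispersal operator satisfies
\begin{itemize}
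\item[\rm(H1)] either $\cL=\Delta$, or $\cL u=J\ast u-u$, where $J\ge0$ is even, bounded and continuous, $\int J=1$, and $\int J(x)e^{\la|x|}dx<\infty$ for all $\la>0$;
\end{itemize}
the nonlinearity satisfies
\begin{itemize}
\item[\rm(H2)] $f$ is continuous in $(t,x,u)\in\R\times\R^d\times[0,1]$ and measurable in $\om$. There are constants $M\ge1$ and $0<\theta\le\theta_0<\tilde\theta<1$ such that the following hold for all $(t,x,\om)$:
\begin{itemize}
\item $f$ is $M$-Lipschitz in $u$, vanishes for $u\in[0,\theta]\cup\{1\}$, and is nonincreasing in $u$ on $[\tilde\theta,1]$;
\item $f\ge f_{\min}(u)$ for a fixed $M$-Lipschitz function $f_{\min}\ge0$ that is positive on $(\theta_0,1)$ and satisfies $\liminf_{u\to1}f_{\min}(u)/(1-u)>0$;
\item for each $\de>0$ there is a constant $\Gamma_\de$ with
\begin{equation}\label{no-quenching}
f(t,x,a,\om)\le\Gamma_\de f(t,x,b,\om),\quad 0\le a\le b\le1-\de;
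\end{equation}
\item in the nonlocal case, $M_0:=\sup f/u<1$, the supremum being over all variables;
\end{itemize}
\end{itemize}
and the randomness satisfies
\begin{itemize}
\item[\rm(H3)] $\om=(\om_k)_{k\in\Z\times\Z^d}$ is an i.i.d.\ family with values in any measurable space, and
\[
f(t+n,x+j,u,\om)=f(t,x,u,\si_{(n,j)}\om),\quad (n,j)\in\Z\times\Z^d,
\]
where $(\si_k\om)_{k'}=\om_{k+k'}$. There is an integer $\rho\ge d$ such that $f(t,x,\cdot,\om)$ depends only on the $\om_k$ with $k\in(t,x)+Q_\rho$.
\end{itemize}

Condition \eqref{no-quenching} says that a reaction which has started does not die down at intermediate temperatures. It plays the role of the non-vanishing conditions in \cite{Zl13,Zl17a}. The last condition in (H2) keeps an isolated point from burning forever by itself, and is used only in Lemma \ref{lem-warm}. A typical example is
\[
f=a(t,x,\om)\,\big(u-\vartheta(t,x,\om)\big)_+(1-u),
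\]
where the amplitude $a$ and the ignition temperature $\vartheta$ are continuous local functions of a space-time Poisson cloud, with values in compact subsets of $(0,\infty)$ and $(0,1)$, and $a\le1$ in the nonlocal case. The dependence of $f$ on $\om$ need not be monotone, nondegenerate or small.

Our main result is the following.

\begin{thm}\label{thm-shape}
Suppose {\rm(H1)--(H3)}. There is a deterministic compact convex set $\cW\subset\R^d$, with $0$ in its interior, and for each $\theta_1\in(\theta_0,1)$ there is $R>0$, such that the following holds almost surely. If $u$ solves \eqref{main-eqn} with compactly supported data $\theta_1\chi_{B_R}\le u(0,\cdot)\le1$, then for every $\eta\in(0,1)$,
\[
\lim_{t\to\infty}\inf_{x\in(1-\eta)t\cW}u(t,x)=1
\quad\text{and}\quad
\lim_{t\to\infty}\sup_{x\notin(1+\eta)t\cW}u(t,x)=0.
\]
\end{thm}

To our knowledge, this is the first shape theorem for ignition nonlinearities that are random in both space and time, and the first for random ignition nonlinearities with nonlocal dispersal as in \eqref{eqn-nonlocal}. The difficult part is the second limit, which excludes even a single hot spot ahead of the burnt region. The proof has four steps.

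\begin{itemize}
\item[\rm(i)] The times at which points become burnt are subadditive. This defines $\cW$ and gives the first limit (Theorem \ref{thm-passage}). The step is standard; compare \cite{LiZl19,ZhZl-sub}.

\item[\rm(ii)] Suppose that hot spots launched from a burnt half-space can move faster than $\cW$ does in the normal direction. Let $H(s)$ measure the heat that they release per unit volume after time $s$. The actual burnt region launches them at all scales, and the temperature cannot exceed $1$. We deduce that $\sum_iH(2^i)<\infty$ (Proposition \ref{prop-summable}).

\item[\rm(iii)] A solution is affected by the noise only where it is hot. If it releases little heat, its future therefore cannot be predicted from the future noise alone. We express this by a variance inequality (Lemma \ref{lem-variance}), inspired by the revealment inequalities of \cite{BKS99,OSSS05,ScSt10}. Its basic device, discarding the unexamined variables and then applying the Cauchy--Schwarz inequality, comes from Schramm and Steif \cite{ScSt10}. The new points are the use of the direction of time, which replaces their Fourier level by the number of time steps, and the use of adapted weights.

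\item[\rm(iv)] We look at the first hot spot to cross a moving barrier. Near it, the solution lies below a freshly launched solution, which does depend on the future noise alone. With (iii), this shows that the expected heat near the crossing point drops by a factor $CH(s)\log s$ at each scale $s$ (Lemma \ref{lem-one-step}). By (ii), the product of these factors decays faster than any power, so the barrier is not crossed.
\end{itemize}

We next consider large initial sets. Let $\mu(x)=\min\{t\ge0\,|\,x\in t\cW\}$ and $h(p)=\max_{x\in\cW}p\cdot x$. We call a unit vector \emph{regular} if it is the only outer unit normal of $\cW$ at some boundary point. We say that $\cW$ \emph{has no corners} if every boundary point has only one outer unit normal; then all unit vectors are regular. For $A\subset\R^d$, put $\mu_A(x)=\inf_{a\in A}\mu(x-a)$.

\begin{thm}\label{thm-homog}
Suppose {\rm(H1)--(H3)}. Let $\theta_1\in(\theta_0,1)$, and let $A\subset\R^d$ be open and nonempty. Assume either that $A=\{x\cdot e<0\}$ with $e$ regular, or that $\cW$ has no corners. Almost surely, if $u^\ep$ solve \eqref{main-eqn} with $\theta_1\chi_{A/\ep}\le u^\ep(0,\cdot)\le\chi_{A/\ep}$, then
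\[
\lim_{\ep\to0}u^\ep\Big(\frac t\ep,\frac x\ep\Big)=
\begin{cases}
1&\text{locally uniformly in }\{t>\mu_A(x)\},\\
0&\text{locally uniformly in }\{0\le t<\mu_A(x)\}.
\end{cases}
\]
\end{thm}

Thus planar fronts in a regular direction $e$ have the deterministic speed $h(e)$, and in the absence of corners the burnt set at time $t$ is $A+t\cW$. There are no corners if $d=1$. There are none either if $\cL$ and the law of $f$ are invariant under rotations, since $\cW$ is then a ball by Theorem \ref{thm-shape}. In these cases the equation homogenizes for every open set $A$.

Two questions are not settled here. One is the existence of front speeds in non-regular directions. Corners do occur for ignition nonlinearities, and the Huygens principle can then fail (see \cite{CLM06,LiZl19}). The other is the case of time independent random media with $d\ge4$, which (H3) does not cover.

Section \ref{sec-properties} collects basic properties of solutions. Section \ref{sec-passage} constructs $\cW$. Section \ref{sec-decay}, the core of the paper, proves exponential decay ahead of the interface. Theorems \ref{thm-shape} and \ref{thm-homog} are proved in Section \ref{sec-proofs}, and Appendix \ref{sec-app} contains the comparison principles.

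\section{Basic properties of solutions}\label{sec-properties}

From now on we assume (H1)--(H3). The letters $C$ and $c$ denote positive deterministic constants that may change from line to line, and $O(T^{-\infty})$ means $O(T^{-q})$ for every $q$. We write $[x]$ for the coordinatewise integer part of $x$, and $f[u](t,x)=f(t,x,u(t,x),\om)$ for the rate of heat release.

Let $P_t=e^{t\cL}$. Let $X_t$ be the L\'evy process with generator $\cL$ started at $0$, let $\bP$ be its law, and put $X_t^*=\sup_{r\le t}|X_r|$. The law of $X_t$ is symmetric. It consists of a density and, in the nonlocal case, an atom of mass $e^{-t}$ at $0$. The density is bounded uniformly in $t\ge1$. For fixed $t>0$ it is bounded below on each ball; in the nonlocal case this holds because $J\ast J$ is continuous and positive near $0$.

Solutions take values in $[0,1]$ and are understood in the sense of Duhamel's formula,
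\begin{equation}\label{duhamel}
u(t)=P_{t-s}u(s)+\int_s^tP_{t-r}f[u](r)\,dr.
\end{equation}
They exist and are unique for measurable data. With $M_0=\sup f/u\le M$, we have
\begin{equation}\label{linear-bounds}
\begin{gathered}
u(s+t)\le e^{M_0t}P_tu(s),\\
e^{-Mt}P_t(1-u(s))\le1-u(s+t)\le P_t(1-u(s)).
\end{gathered}
\end{equation}
Let $\cF_n$ be generated by the $\om_{(m,j)}$ with $m\le n$. A solution with deterministic data is $\cF_{n+\rho}$-measurable up to time $n$.

The first lemma says that burnt regions expand.

\begin{lem}\label{lem-spreading}
There are $\theta_*\in(\tilde\theta,1)$, $\de_0\in(0,1)$ and $R_*,c_0,\beta>0$ such that the following hold.
\begin{itemize}
\item[\rm(i)] Suppose that $u(t_0,\cdot)\ge\theta_*\chi_{B_{R_*}(x_0)}$, or that $u$ is a solution for $t\ge t_0-1$ and $u(t_0,x_0)\ge1-\de_0$. Then
\[
u(t_0+t,x)\ge1-Ce^{-\beta t},\quad t\ge0,\ |x-x_0|\le c_0t+\sqrt d.
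\]
\item[\rm(ii)] For each $\theta_1\in(\theta_0,1)$ there are $R>0$ and an integer $n\ge1$ such that $u(0,\cdot)\ge\theta_1\chi_{B_R}$ implies $u(n,\cdot)\ge\theta_*\chi_{B_{R_*}}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $(t_0,x_0)=(0,0)$. Choose $\theta_*$ and $\beta_0>0$ with $f_{\min}(u)\ge\beta_0(1-u)$ on $[\theta_*,1]$. Let $g$ be smooth and nonincreasing, equal to $\theta_*$ on $(-\infty,0]$ and to a negative constant near $+\infty$, with $g''>0$ wherever $0\le g\le(\theta_0+\theta_*)/2$. Put
\[
\psi(t,x)=g\big(\ep(|x|-\ep^{-2}-\ep^2t)\big).
\]
Taylor's formula gives $\psi_t=O(\ep^3)$ and $\cL\psi=\ep^2q(x/|x|)g''+O(\ep^3)$. Here $q=1$ in the local case and $q(e)=\frac12\int J(y)(e\cdot y)^2dy\ge c$ in the nonlocal case. Since $f_{\min}\ge c$ on $[(\theta_0+\theta_*)/2,\theta_*]$, we can fix a small $\ep$ such that $\psi_t\le\cL\psi+f_{\min}(\psi)$ wherever $\psi\ge0$. Choose $R_*$ so that $\psi(0,\cdot)\le0$ outside $B_{R_*}$.

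Under the first assumption, Proposition \ref{prop-comparison} gives $u\ge\psi$, so $u\ge\theta_*$ for $|x|\le\ep^2t$. For $|x|\le\ep^2t/4$, the same proposition applied to $1-u$ on $[t/2,t]\times B_{\ep^2t/4}(x)$ gives
\[
1-u(t,x)\le e^{-\beta_0t/2}+\bP(X^*_{t/2}\ge\ep^2t/4).
\]
The claim follows from \eqref{exit-slow}. It is vacuous for bounded $t$ if $C$ is large.

Under the second assumption, \eqref{linear-bounds} gives $\int_{B_R}(1-u(-1,x))dx\le C_R\de_0$ for every $R$. Hence, for $n\ge1$ and $x\in B_{R_*}$,
\[
1-u(n-1,x)\le e^{-n}+\bP(X_n^*\ge R-R_*)+C_R'\de_0.
\]
Choosing $n$, $R$ and $\de_0$ in this order makes the right side at most $1-\theta_*$. We are then in the first case, with a smaller $c_0$ and a larger $C$.

(ii) Let $y'=f_{\min}(y)$ with $y(0)=\theta_1$, and choose $n$ with $y(n)>\theta_*$. Proposition \ref{prop-comparison}, applied to $y-u$, gives $u(n,\cdot)\ge y(n)-e^{Mn}\bP(X_n^*\ge R-R_*)$ on $B_{R_*}$. Take $R$ large.
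\end{proof}

The next lemma bounds the total heat release.

\begin{lem}\label{lem-budget}
For each $K$ there is $C$ such that $\int_I\int_{B_r(x_0)}f[u]\le Cr^d$ for every solution $u$, every $r\ge1$, every $x_0$ and every time interval $I$ of length at most $Kr$.
\end{lem}

\begin{proof}
By \eqref{exit}, there is $K'$ with $\bP(X^*_{Kr}\ge K'r)\le\frac12$ for all $r\ge1$. Integrate \eqref{duhamel} at time $\sup I$ over $B_{(K'+1)r}(x_0)$. Since $f\ge0$ and $u\le1$, this gives $\frac12\int_I\int_{B_r(x_0)}f[u]\le|B_{(K'+1)r}|$.
\end{proof}

We now identify, slightly in advance, the noise variables that can affect a solution.

\begin{lem}\label{lem-warm}
There are an integer $n_0>\rho$ and $R_0,\theta'>0$ with the following property. Let $k=(n,j)\in\Z\times\Z^d$, and let $u$ be a solution with initial time at most $n-n_0$. Call $k$ \emph{warm} if
\[
\int_{B_{R_0}(j)}u(n-n_0,x)\,dx\ge\theta'.
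\]
If $k$ is not warm, then $u\le\theta$ on $k+Q_\rho$, and changing $\om_k$ changes neither $u$ nor $f[u]$.
\end{lem}

\begin{proof}
For $(t,x)\in k+Q_\rho$, estimate $u(t,x)$ by \eqref{linear-bounds} from time $n-n_0$. The atom, if present, contributes at most $e^{-(1-M_0)(n_0-\rho)}$. The complement of $B_{R_0}(j)$ contributes at most $e^{M(n_0+\rho)}\bP(X^*_{n_0+\rho}\ge R_0-\rho)$. If $k$ is not warm, the rest is at most $Ce^{M(n_0+\rho)}\theta'$. Choosing $n_0$, $R_0$ and $\theta'$ in this order makes each term at most $\theta/3$.

Changing $\om_k$ alters the nonlinearity only on $k+Q_\rho$, where both the old and the new nonlinearity vanish at $u$. The last assertion follows by uniqueness.
\end{proof}

Finally, a solution decays exponentially ahead of any moving barrier that its warm points have not crossed.

\begin{lem}\label{lem-barrier}
For each $K\ge1$ there is $\la_K\in(0,1]$ such that the following holds for $0<\la\le\la_K$. Let $\Phi(t,x)$ be smooth, with $-K'\le\Phi_t\le-1/K$, $|\nabla\Phi|\le K$ and $|D_x^2\Phi|\le\la$. Let $u$ be a solution with $u(0,\cdot)\le e^{-\la\Phi(0,\cdot)}$. Then $u\le e^{Mt}e^{-\la\Phi}$. If no warm point $(n,j)$ with $n_0\le n\le N$ has $\Phi(n,j)\ge0$, then
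\[
u\le Ce^{-\la\Phi}\quad\text{on }[0,N]\times\R^d,
\]
where $C$ depends on $\Phi$ only through $K$ and $K'$.
\end{lem}

\begin{proof}
By Taylor's formula and the symmetry of $J$, $\cL e^{-\la\Phi}\le C_K\la^2e^{-\la\Phi}$. For small $\la$ this is at most $\partial_te^{-\la\Phi}$, so the first claim follows from \eqref{linear-bounds}. This also settles the second claim for $t\le n_0$.

For $n_0\le t\le N$, we have $(t,x)\in(\lfloor t\rfloor,[x])+Q_\rho$. By Lemma \ref{lem-warm}, $f[u]=0$ wherever $\Phi\ge C':=K'+K\sqrt d$. Let $w=u-Ce^{-\la\Phi}$ with $C\ge\max\{e^{Mn_0},e^{C'}\}$. Where $w>0$ we have $\Phi>C'$, and hence $w_t\le\cL w$. Proposition \ref{prop-comparison} gives $w\le0$.
\end{proof}

\section{Passage times}\label{sec-passage}

In this section we construct $\cW$. Let $u^0$ be the solution with $u^0(0,\cdot)=\theta_*\chi_{B_{R_*}}$, and define
\[
\tau(x)=\min\big\{n\in\Z\,\big|\,n\ge1,\ u^0(n,[x])\ge1-\de_0\big\},\quad x\in\R^d.
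\]
Lemma \ref{lem-spreading} gives
\begin{gather}
\tau(0)\le C,\qquad|\tau(x)-\tau(x')|\le C(1+|x-x'|),\label{tau-lip}\\
u^0(t,x)\ge1-Ce^{-\beta(t-\tau(x))}\quad\text{for }t\ge\tau(x),\label{tau-behind}\\
u^0(t,x)<1-\de_0\quad\text{for }1\le t<\tau(x)-C.\label{tau-ahead}
\end{gather}
Moreover, $\tau(x)\ge c|x|-C$ by \eqref{linear-bounds} and \eqref{exit}.

\begin{thm}\label{thm-passage}
There is a convex, positively homogeneous function $\mu$, with $c|x|\le\mu(x)\le C|x|$, such that
\begin{itemize}
\item[\rm(i)] $\EE\tau(x)=\mu(x)+o(|x|)$ as $|x|\to\infty$;
\item[\rm(ii)] for each $\de>0$ there are $C,c>0$ such that, whenever $|x'-x|\le R$,
\[
\PP\big(\tau(x')-\tau(x)>\mu(x'-x)+\de R\big)\le Ce^{-cR}.
\]
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{lem-spreading}, there is an integer $n_1>2\rho$ such that
\[
u^0(\tau(x)+n_1,\cdot)\ge\theta_*\chi_{B_{R_*}([x])}.
\]
Now $\tau(x)$ is a stopping time for $(\cF_{n+\rho})_n$. After time $\tau(x)+n_1$, the nonlinearity involves only noise with time index larger than $\tau(x)+\rho$. That noise is independent of $\cF_{\tau(x)+\rho}$ and has the original law. By comparison, for $x,z\in\Z^d$,
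\[
\tau(x+z)\le\tau(x)+n_1+\tau'(z),
\]
where $\tau'$ is a copy of $\tau$ independent of $\cF_{\tau(x)+\rho}$. So $a(z)=\EE\tau(z)+n_1$ is subadditive on $\Z^d$, and $c|z|-C\le a(z)\le C(1+|z|)$. As usual, $\mu(z)=\lim_na(nz)/n$ extends to a convex, positively homogeneous function, and $a(z)=\mu(z)+o(|z|)$. This proves (i).

For (ii), fix a large $\ell$. Join $[x]$ to $[x']$ by at most $R/\ell+C$ lattice steps $z_i$ that follow the segment between them to within $\sqrt d$. We take all steps but the last of length $\ell+O(1)$, and the last no longer. If $\ell$ is large, then
\[
\sum_ia(z_i)\le\mu(x'-x)+\de R/2+C\ell.
\]
Restart the solution as above after each step. Then $\tau(x')-\tau(x)$ is at most a sum of independent variables that have means $a(z_i)$ and are bounded by $C\ell$. Hoeffding's inequality gives (ii).
\end{proof}

We define $\cW=\{\mu\le1\}$, which agrees with the notation of the introduction. Put $h_{\min}=\min_{|e|=1}h(e)>0$. A unit vector $e$ is regular exactly when there is $y$ with $\mu(y)=1$ such that $\mu$ is differentiable at $y$ and $\nabla\mu(y)=e/h(e)$.

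\section{Exponential decay ahead of the interface}\label{sec-decay}

Let $\la_0$ be the constant $\la_K$ of Lemma \ref{lem-barrier} for $K=\max\{2,1/h_{\min}\}$. Fix a unit vector $e$ and $\la\in(0,\la_0]$. Put $\phi_\la(r)=\min\{1,e^{-\la r}\}$, and let $U=U^{e,\la}$ be the solution with $U(0,x)=\phi_\la(x\cdot e)$. We call a speed $v>0$ \emph{admissible} if for every $\de>0$,
\[
\PP\Big(U(t,x)\le e^{-\la(x\cdot e-vt-\de T)}\ \text{for all }0\le t\le T,\ |x|\le T^2\Big)=1-O(T^{-\infty}).
\]
By \eqref{linear-bounds},
\begin{equation}\label{U-crude}
U(t,x)\le e^{Ct-\la x\cdot e},
\end{equation}
so large speeds are admissible. Let $c^+$ be the infimum of the admissible speeds. Every $v>c^+$ is admissible. This section is devoted to the following theorem.

\begin{thm}\label{thm-decay}
If $e$ is regular and $\la\in(0,\la_0]$, then $c^+\le h(e)$.
\end{thm}

For $v>0$ and $\zeta\in(0,1)$, set $D_s=(s,vse)+Q_{\zeta s}$ and
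\[
H(s)=s^{-d}\,\EE\iint_{D_s}f[U]+\PP\Big(\sup_{D_s}U\ge1-\frac{\de_0}2\Big).
\]
In Subsection \ref{subsec-summable} we show that, if the theorem fails, then $H$ is summable over dyadic scales for some $v<c^+$. Subsections \ref{subsec-variance} and \ref{subsec-multiscale} develop an estimate from which we conclude, in Subsection \ref{subsec-proof}, that such a $v$ would be admissible.

\subsection{Summability of the heat release}\label{subsec-summable}

\begin{prop}\label{prop-summable}
Suppose that $e$ is regular and $c^+>h(e)$. Then there is $\zeta\in(0,1)$ such that $v=c^+-\zeta>h(e)$ and $\sum_iH(2^i)<\infty$.
\end{prop}

We launch a copy of $U$ from deep inside the burnt region of $u^0$, so that it could overtake the interface only shortly before time $s$. Its heat then either appears in $u^0$ ahead of the interface, or makes the interface accelerate. Both effects turn out to be summable. The averaging of increments of $\tau$ used below is familiar from first-passage percolation (see \cite{DaHa14}), and the summation of second differences from quantitative differentiation (see \cite{Do85}).

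\begin{proof}
Put $\bar c=h(e)$, $p=e/\bar c$ and $\ga=c^+-\bar c$. Take $y$ with $\mu(y)=1$ and $\nabla\mu(y)=p$. With $K_0$ from \eqref{exit-fast}, let
\[
K_*=K_0+2c^++1,\qquad\ka_0=\min\{\la\ga/4,\ \beta\ga/(8\bar c)\}.
\]
Choose $\eta\in(0,\ga/8)$ with $4M\eta/\ga\le\ka_0$, and put $\al=\eta/\bar c$. Choose $\zeta\in(0,\min\{1,\ga\})$ and $\de>0$ with
\[
2M\zeta\le\ka_0,\qquad(1+2/\bar c)\zeta\le\al/4,\qquad\de\le\min\{\al/32,\eta/4\}.
\]
Since $\mu$ is differentiable at $y$, there is a power of two $L$ such that
\begin{equation}\label{differentiable}
\mu(Ly+z)\le L+p\cdot z+\de,\quad|z|\le K_*.
\end{equation}
Below, $s$ is a large power of two, and all constants are independent of $s$ and $x$.

\emph{Step 1: the interface near a point.} For $x\in\R^d$, let
\begin{gather*}
b=b(x,s)=2\tau(x)-\tau(x-Lsy)-\tau(x+Lsy),\\
\cA_1=\cA_1(x,s)=\{\tau(x)-\tau(x-Lsy)\ge(L-\de)s\}\in\cF_{\tau(x)+\rho}.
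\end{gather*}
Let $\cA_2$ be the event that $\tau(x'')-\tau(x')\le\mu(x''-x')+\de s$ for all $x',x''$ within distance $(L|y|+K_*)s$ of $x$. By Theorem \ref{thm-passage}(ii) and a union bound over lattice points, $\PP(\cA_2^c)\le Ce^{-cs}$.

Let $|z|\le K_*s$. On $\cA_2$, \eqref{differentiable} gives
\begin{align*}
\tau(x+z)&\le\tau(x-Lsy)+Ls+p\cdot z+2\de s,\\
\tau(x+Lsy)&\le\tau(x+z)+Ls-p\cdot z+2\de s.
\end{align*}
Therefore, on $\cA_1\cap\cA_2$,
\begin{equation}\label{flat}
p\cdot z-b-3\de s\le\tau(x+z)-\tau(x)\le p\cdot z+3\de s.
\end{equation}

\emph{Step 2: comparison with a launched solution.} Let $t_0=\tau(x)+n_1$ and $x_0=[x-(\ga-\eta)se]$. Define
\[
V(t,z)=U(t,z;\si_{(t_0,x_0)}\om),\qquad\bar u(t,z)=u^0(t_0+t,x_0+z).
\]
These two functions solve the same equation. Moreover, $V$ has the law of $U$ and is independent of $\cA_1$. Put $S(z)=(z\cdot e-(\ga-\eta)s)/\bar c$. By \eqref{flat}, on $\cA_1\cap\cA_2$,
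\begin{equation}\label{flat2}
S(z)-b-4\de s\le\tau(x_0+z)-t_0\le S(z)+4\de s,\quad|z|\le(K_*-c^+)s.
\end{equation}
Let $\cA_3$ be the event that $V(t,z)\le\theta$ whenever $t\le2s$, $|z|\le K_*s$ and $z\cdot e\ge c^+t+\de s$. Since $c^++\de/4$ is admissible, $\PP(\cA_3^c)\le C/s$.

We claim that on $\cA_1\cap\cA_2\cap\cA_3$,
\begin{equation}\label{dominated}
V\le\bar u+Ce^{-cs}\quad\text{on }D_s.
\end{equation}
Let $|z|\le(K_*-c^+)s$. If $z\cdot e\ge\ga s/2$, then $V(0,z)\le e^{-2\ka_0s}$. Otherwise \eqref{flat2} gives $\tau(x_0+z)\le t_0-\ga s/(4\bar c)$, and \eqref{tau-behind} gives $1-\bar u(0,z)\le Ce^{-2\ka_0s}$. In both cases,
\[
V(0,z)-\bar u(0,z)\le Ce^{-2\ka_0s}.
\]
Next let $t\le t_1:=(1-2\eta/\ga)s$. If $z\cdot e\ge c^+t+\de s$, then $V(t,z)\le\theta$. Otherwise $S(z)\le t-(\eta-\de)s/\bar c$, so $\tau(x_0+z)\le t_0+t-\al s/2$ and $\bar u(t,z)\ge\tilde\theta$. In both cases, (H2) shows that $f[V]\le f[\bar u]$ wherever $V>\bar u$. We apply Proposition \ref{prop-comparison} to $V-\bar u$, with $R=K_0s$, with $a=0$ up to time $t_1$, and with $a=M$ afterwards. On $D_s$ this gives
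\[
V-\bar u\le Ce^{-2\ka_0s}e^{M(2\eta/\ga+\zeta)s}+e^{-s}\le Ce^{-\ka_0s}+e^{-s},
\]
which is \eqref{dominated}.

On $D_s$, the choice of $\zeta$ gives $\frac34\al s\le S(z)-t\le\frac54\al s$. Suppose in addition that $b\le\al s/8$. Then \eqref{flat2} yields
\[
\al s/2\le\tau(x_0+z)-(t_0+t)\le2\al s,\quad(t,z)\in D_s.
\]
So $\bar u<1-\de_0$ on $D_s$ by \eqref{tau-ahead}. By \eqref{dominated} and \eqref{no-quenching}, we have on $D_s$
\[
V<1-\de_0/2,\qquad f[V]\le\Gamma_{\de_0}f[\bar u]+Ce^{-cs}.
\]
The variable $s^{-d}\iint_{D_s}f[V]+\one\{\sup_{D_s}V\ge1-\de_0/2\}$ has mean $H(s)$ and is independent of $\cA_1$. It is bounded by $C$, by Lemma \ref{lem-budget}. Setting
\[
\Psi_s(x')=\int_0^\infty f[u^0](t,x')\,\one\{\al s/2\le\tau(x')-t\le2\al s\}\,dt,
\]
we conclude that
\begin{equation}\label{one-scale}
H(s)\,\PP(\cA_1(x,s))\le\frac C{s^d}\,\EE\int_{B_{K_*s}(x)}\Psi_s+\frac C{s^2}\,\EE\,b(x,s)^2+\frac Cs.
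\end{equation}

\emph{Step 3: summation over scales.} Fix an integer $I$ and put $r=(K_*+2\al)2^I$. Let $x=\xi y+z$, where $\xi$ is uniform in $[0,n]$ and $z$ is uniform in $B_r$. Write $\langle\cdot\rangle$ for the expectation over $(\xi,z,\om)$. We consider dyadic $s\le2^I$, and let $n\to\infty$ with $I$ fixed.

Averaging over $z$ gives
\[
\Big\langle s^{-d}\int_{B_{K_*s}(x)}\Psi_s\Big\rangle\le Cr^{-d}\Big\langle\int_{B_{2r}(\xi y)}\Psi_s\Big\rangle.
\]
A point $(t,x')$ contributes to $\Psi_s$ for at most three dyadic $s$. By \eqref{tau-lip}, the contributing times for $x'\in B_{2r}(\xi y)$ lie in an interval of length $Cr$. By Lemma \ref{lem-budget}, the sum of the right side over $s$ is therefore at most $C$.

For $\ell\ge1$, the quotient $q_\ell(x)=(\tau(x+\ell y)-\tau(x))/\ell$ is bounded by $C$. With $\ell=Ls$, the parallelogram law reads
\[
b(x,s)^2/\ell^2=2q_\ell(x-\ell y)^2+2q_\ell(x)^2-4q_{2\ell}(x-\ell y)^2.
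\]
Hence $\langle b^2\rangle/\ell^2=4\langle q_\ell^2\rangle-4\langle q_{2\ell}^2\rangle+O(\ell/n)$. The sum over $s$ telescopes and is at most $C+o(1)$.

Finally, telescoping in $\xi$ and Theorem \ref{thm-passage}(i) give $\langle q_\ell(x-\ell y)\rangle\to\mu(y)=1$ as $n\to\infty$. By Theorem \ref{thm-passage}(ii),
\[
\ep_\ell:=\sup_x\EE(q_\ell(x)-1)_+\to0\quad\text{as }\ell\to\infty.
\]
So $\langle(1-q_\ell(x-\ell y))_+\rangle\le\ep_\ell+o(1)$. Since $\cA_1^c=\{1-q_\ell(x-\ell y)>\de/L\}$, there is $i_0$, independent of $I$, such that $\langle\one_{\cA_1}\rangle\ge\frac12$ for $2^{i_0}\le s\le2^I$ and large $n$.

Averaging and summing \eqref{one-scale} now gives $\sum_{i=i_0}^IH(2^i)\le C$, with $C$ independent of $I$.
\end{proof}

\subsection{A variance inequality}\label{subsec-variance}

The following lemma concerns only the product structure of the noise.

\begin{lem}\label{lem-variance}
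Let $Z$ be a random variable independent of $\om$, and let $\cF'_t$ be generated by $\cF_t$ and $Z$. Let $\cV\subset\Z\times\Z^d$ and $I\subset\Z$ be finite, and let $\cG$ be generated by $(\om_k)_{k\in\cV}$. For each $k=(n,j)\in\cV$, let $w_t(k)$, for $t\in I$ with $t<n$, be bounded $\cF_t'$-measurable variables. Let $F$ be a bounded function of $(Z,\om)$ such that, for each $k\in\cV$, $F$ does not depend on $\om_k$ on the event $\{\sum_tw_t(k)\ne1\}$. Then
\[
\operatorname{Var}\big(\EE[F\,|\,\cG]\big)\le|I|\,\Big(\max_{k\in\cV}\sum_t\EE\,w_t(k)^2\Big)\,\EE F^2.
\]
\end{lem}

\begin{proof}
List $\cV$ as $k_1,k_2,\dots$ with nondecreasing time indices $n(k_i)$. Let $\cG_i$ be generated by $\om_{k_i},\om_{k_{i+1}},\dots$. Let $F_i$ be $F$ minus its average over $\om_{k_i}$. The variables
\[
\Delta_i=\EE[F\,|\,\cG_i]-\EE[F\,|\,\cG_{i+1}]=\EE[F_i\,|\,\cG_i]
\]
are orthogonal, and the variance equals $\sum_i\EE\Delta_i^2$. For $t<n(k_i)$, put
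\[
\Delta_{t,i}=\EE[F\,|\,\cF'_t\vee\cG_i]-\EE[F\,|\,\cF'_t\vee\cG_{i+1}]=\EE[F_i\,|\,\cF'_t\vee\cG_i].
\]
For fixed $t$, these variables are also orthogonal in $i$, so $\sum_i\EE\Delta_{t,i}^2\le\EE F^2$.

By assumption, $F_i=F_i\sum_tw_t(k_i)$. Therefore
\[
\Delta_i=\sum_t\EE\big[w_t(k_i)\,\Delta_{t,i}\,\big|\,\cG_i\big].
\]
The weights $w_t(k_i)$ are independent of $\cG_i$. The conditional Cauchy--Schwarz inequality thus gives
\[
\EE\Delta_i^2\le\Big(\sum_t\EE\,w_t(k_i)^2\Big)\Big(\sum_t\EE\Delta_{t,i}^2\Big).
\]
Summing over $i$ proves the lemma.
\end{proof}

\subsection{A multiscale estimate}\label{subsec-multiscale}

In this subsection we fix $v>0$, $\zeta\in(0,1)$ and $C_1\ge1$. Let $R$ be a positive integer, and let $u$ be a solution with deterministic continuous data at time $-R$. For integers $1\le r\le R$, define
\begin{gather*}
E_r=\big\{u(t,x)\le C_1e^{-\la(x\cdot e-vt)}\ \text{for }-R\le t\le-r,\ |x|\le R\big\},\\
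m(r)=r^{-d}\,\EE\Big[\one_{E_r}\iint_{Q_r}f[u]\Big].
\end{gather*}
The events $E_r\in\cF_{-r+\rho}$ increase with $r$, and $m(r)\le C$ by Lemma \ref{lem-budget}. All constants in this subsection are independent of $R$ and $u$.

\begin{prop}\label{prop-multiscale}
If $\sum_iH(2^i)<\infty$, then
\[
\PP\big(E_1\cap\{(0,0)\text{ is warm}\}\big)=O(R^{-\infty}).
\]
\end{prop}

We first construct weights for Lemma \ref{lem-variance}. A point can be warm only because of heat released earlier. Heat released $b$ steps earlier is known for $b+1$ steps, so its weight can be spread over all of them.

\begin{lem}\label{lem-weights}
Let $\ep_1=\min\{v,1\}/8$. There is $r_0$ such that the following holds for $r_0\le r\le R$. For each lattice point $k=(n,j)\in Q_{\ep_1r}$, there are $\cF_t$-measurable variables $w_t(k)\in[0,1]$, indexed by the integers $-r<t<n$, such that
\begin{gather*}
\sum_tw_t(k)=1\quad\text{on }E_r\cap\{k\text{ is warm}\},\\
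\sum_k\sum_t\EE\,w_t(k)^2\le Cr^dm(r)\log r.
\end{gather*}
\end{lem}

\begin{proof}
Put $n'=n-n_0$. For integers $0\le b<n'+r$, let
\[
\xi_b(k)=\one_{E_r}\int_{B_{R_0}(j)}\int_{n'-b-1}^{n'-b}P_{n'-t}\big(\chi_{Q_r}f[u](t,\cdot)\big)(x)\,dt\,dx,
\]
and let $\xi_b(k)=0$ for larger $b$. The variable $\xi_b(k)$ is $\cF_{n'-b+\rho}$-measurable.

Apply \eqref{duhamel} between the times $-r$ and $n'$. For large $r$ we have $B_{R_0}(j)\subset B_{2\ep_1r}$. On $E_r$ we have $u(-r,\cdot)\le C_1e^{-\la vr/2}$ in $B_{4\ep_1r}$. Hence, on $E_r$,
\[
\int_{B_{R_0}(j)}u(n',x)dx-\sum_b\xi_b(k)\le|B_{R_0}|\Big(C_1e^{-\la vr/2}+(1+2Mr)\bP(X^*_{2r}\ge2\ep_1r)\Big).
\]
By \eqref{exit-slow}, the right side is at most $\theta'/2$ for large $r$. Define
\[
S_b=\min\Big\{1,\frac2{\theta'}\sum_{a\ge b}\xi_a(k)\Big\},\qquad p_b=S_b-S_{b+1}.
\]
Then $0\le p_b\le2\xi_b(k)/\theta'$ and $\sum_bp_b\le1$, with equality on $E_r\cap\{k\text{ is warm}\}$. Set
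\[
w_{n'-a+\rho}(k)=\sum_{b\ge a}\frac{p_b}{b+1},\quad0\le a<n'+r,
\]
and let the remaining weights vanish. These weights have the required measurability, and their sum is $\sum_bp_b$. By the Cauchy--Schwarz inequality,
\[
\sum_tw_t(k)^2\le\sum_{a\ge0}\sum_{b\ge a}\frac{p_b}{(b+1)^2}\le\frac2{\theta'}\sum_{b\le2r}\frac{\xi_b(k)}{b+1}.
\]
Since $P_t$ preserves integrals, $\sum_k\xi_b(k)\le C\one_{E_r}\iint_{Q_r}f[u]$ for each $b$. The estimate follows.
\end{proof}

The next lemma passes from one scale to the next.

\begin{lem}\label{lem-one-step}
There are powers of two $K_1<K_2$ and a constant $\ell_0$ such that, for all integers $\ell_0\le\ell\le R/K_2$,
\[
m(\ell)\le C\big(H(K_1\ell)+e^{-\ell}\big)\,m(K_2\ell)\log\ell.
\]
\end{lem}

\begin{proof}
Take $K_1\ge(v+5)/\zeta$ and $K_2\ge(K_0+3)K_1/\ep_1$. Put $s=K_1\ell$ and $r=K_2\ell$. Let $\cV$ be the set of lattice points in $Q_{(K_0+2)s}$, and let $\cG$ be generated by $(\om_k)_{k\in\cV}$.

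\emph{Step 1: a random shift.} Let $Z=(Z_0,Z')$ be uniform on the lattice points of $Q_\ell$ and independent of $\om$. Put
\[
\tilde\om=\si_{-Z}\om,\qquad\tilde u(t,x)=u(t+Z_0,x+Z';\tilde\om),\qquad\tilde E=\{\tilde\om\in E_\ell\}.
\]
Then $\tilde\om$ has the law of $\om$ and is independent of $Z$, and $\tilde u$ solves \eqref{main-eqn} in the medium $\om$. Define
\[
Y=\one_{\tilde E}f[\tilde u],\qquad N=\ell^{-d}\iint_{Q_{2\ell}}Y.
\]
Since $Q_\ell\subset Z+Q_{2\ell}\subset Q_r$ and $E_\ell\subset E_r$, and by Lemma \ref{lem-budget},
\begin{equation}\label{N-bounds}
m(\ell)\le\EE N\le Cm(r),\qquad N\le C.
\end{equation}

For $k\in\cV$ we have $k+Z\in Q_{\ep_1r}$. Let $\tilde w_t(k)$ be the weight $w_{t+Z_0}(k+Z)$ of Lemma \ref{lem-weights}, evaluated at $\tilde\om$, and let it be zero where this is undefined. It is $\cF'_t$-measurable, and it vanishes unless $t\in I:=\Z\cap[-2r,2r]$ and $t$ is less than the time index of $k$. As $Z$ takes at least $c\ell^{d+1}$ values,
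\[
|I|\sum_t\EE\,\tilde w_t(k)^2\le Cr\,\ell^{-d-1}r^dm(r)\log r\le\ka:=Cm(r)\log\ell.
\]

If $\sum_t\tilde w_t(k)\ne1$, then $\tilde\om\notin E_r$ or $k$ is not warm for $\tilde u$. Neither of these events depends on $\om_k$. In the first case $Y=0$. In the second case, Lemma \ref{lem-warm} shows that $\tilde u$, $\tilde E$ and $Y$ do not depend on $\om_k$. So Lemma \ref{lem-variance} applies to $N$ and to $\sqrt{Y(t,x)}$.

For $(t,x)\in Q_{2\ell}$, the event $Y(t,x)>0$ forces $\sum_t\tilde w_t(k)=1$ at the lattice point $k=(\lfloor t\rfloor,[x])$. By the Cauchy--Schwarz inequality, it has probability at most $\ka$. Hence $(\EE\sqrt Y)^2\le\ka\,\EE Y$ at each point of $Q_{2\ell}$. Together with \eqref{N-bounds}, Lemma \ref{lem-variance} gives
\begin{equation}\label{L2}
\big\|\EE[\sqrt{Y(t,x)}\,|\,\cG]\big\|_2^2\le2\ka\,\EE Y(t,x),\qquad\big\|\EE[N\,|\,\cG]\big\|_2^2\le C\ka\,\EE N.
\end{equation}

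\emph{Step 2: a $\cG$-measurable upper bound.} Let $z_0=[(vs-(v+2)\ell)e]$ and
\[
W(t,x)=U(t+s,x+z_0;\si_{(-s,-z_0)}\om).
\]
This is a solution in the medium $\om$ for $t\ge-s$. The choice of $K_1$ gives $(s,z_0)+Q_{2\ell}\subset D_s$. On $\tilde E$, for $|x|\le(K_0+1)s$ and large $\ell$,
\begin{align*}
\tilde u(-s,x)&\le\min\big\{1,C_1e^{-\la(x\cdot e+vs-(v+1)\ell)}\big\}\\
&\le\phi_\la((x+z_0)\cdot e)=W(-s,x).
\end{align*}
Let $\hat W$ be obtained from $W$ by replacing every $\om_k$ with $k\notin\cV$ by a fixed value. Then $\hat W$ is $\cG$-measurable, and its nonlinearity agrees with $f$ on $Q_{(K_0+1)s}$. By Corollary \ref{cor-finite-speed}, on $Q_{2\ell}$ we have $|W-\hat W|\le e^{-s}$ always, and $\tilde u\le\hat W+e^{-s}$ on $\tilde E$.

Define the $\cG$-measurable objects
\[
B=\Big\{\sup_{Q_{2\ell}}\hat W\ge1-\frac{\de_0}4\Big\},\qquad\hat Y=\Gamma_{\de_0/4}f[\hat W]+Me^{-s}\quad\text{on }Q_{2\ell}.
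\]
By \eqref{no-quenching}, $Y\le\hat Y$ on $B^c$. Writing $\hat H=H(s)+e^{-\ell}$, we also have
\[
\PP(B)\le\hat H,\qquad\ell^{-d}\iint_{Q_{2\ell}}\EE\hat Y\le C\hat H.
\]

\emph{Step 3: conclusion.} At each point of $Q_{2\ell}$, conditioning on $\cG$ and using \eqref{L2} gives
\[
\EE[Y\one_{B^c}]\le\EE\big[\sqrt Y\sqrt{\hat Y}\big]\le(2\ka\,\EE Y)^{1/2}(\EE\hat Y)^{1/2}.
\]
Integrating over $Q_{2\ell}$, we get $\EE[N\one_{B^c}]\le C(\ka\hat H\,\EE N)^{1/2}$. In the same way,
\[
\EE[N\one_B]\le\PP(B)^{1/2}\big\|\EE[N\,|\,\cG]\big\|_2\le C(\ka\hat H\,\EE N)^{1/2}.
\]
Adding the two estimates gives $\EE N\le C\ka\hat H$. By \eqref{N-bounds}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-multiscale}]
We may assume that $r_0\ge\ell_0$ and that $r_0$ is a power of two. Put $r_i=r_0K_2^i$ and $a_i=H(K_1r_i)+e^{-r_i}$, so that $\sum_ia_i<\infty$. Let $n$ be the largest integer with $r_n\le R$. By Lemma \ref{lem-one-step} and the inequality between arithmetic and geometric means,
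\[
m(r_0)\le m(r_n)\prod_{i<n}C(i+1)a_i\le C\Big(\frac Cn\sum_{i<n}(i+1)a_i\Big)^n.
\]
The expression in parentheses tends to $0$ as $n\to\infty$, by Kronecker's lemma. Since $n\ge c\log R$ for large $R$, we obtain $m(r_0)=O(R^{-\infty})$.

Finally, use Lemma \ref{lem-weights} with $r=r_0$ and $k=(0,0)$. On $E_1\cap\{k\text{ is warm}\}$ we have $1\le r_0\sum_tw_t(k)^2$. So this event has probability at most $Cm(r_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-decay}}\label{subsec-proof}

Suppose that $c^+>h(e)$, and take $\zeta$ and $v=c^+-\zeta$ from Proposition \ref{prop-summable}. We show that $v$ is admissible, which contradicts the definition of $c^+$.

Fix $\de>0$. For large $T$, Lemma \ref{lem-barrier} applies to $U$ and
\[
\Phi(t,x)=x\cdot e-vt-\de T/2-T^{-2}\sqrt{1+|x|^2}.
\]
Call a warm point $(n,j)$ with $n_0\le n\le\lceil T\rceil$ and $\Phi(n,j)\ge0$ a \emph{crossing}. If there is no crossing, then $U\le Ce^{-\la\Phi}$ up to time $T$. For large $T$ this implies the inequality in the definition of admissibility.

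If there is a crossing, consider one with minimal $n$. Since it is warm, \eqref{U-crude} gives $j\cdot e\le Cn$. Since $\Phi(n,j)\ge0$, it follows that $n\ge cT$ and $|j|\le CT^3$. So there are only polynomially many possible points $(n,j)$.

Fix one of them. If it is a crossing with minimal $n$, then $U\le Ce^{-\la\Phi}$ up to time $n-1$ by Lemma \ref{lem-barrier}, and
\[
\Phi(n+t,j+x)\ge x\cdot e-vt-1,\quad|x|\le n.
\]
The function $u=U(n+\cdot,j+\cdot)$ is a solution in the medium $\si_{(n,j)}\om$, with deterministic data at time $-n$. For this solution, $(0,0)$ is warm and the event $E_1$ of Subsection \ref{subsec-multiscale} occurs, with $R=n$ and with $C_1$ independent of $T$, $n$ and $j$. By Proposition \ref{prop-multiscale}, this has probability $O(T^{-\infty})$. A union bound over $(n,j)$ shows that $v$ is admissible.\qed

\section{Spreading and homogenization}\label{sec-proofs}

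In this section we prove the two main theorems, starting with a lower bound that serves for both. By Theorem \ref{thm-passage}(ii), a union bound and the Borel--Cantelli lemma, the following holds almost surely. For every integer $n\ge1$, every rational $\de>0$ and all large integers $T$,
\[
\tau(z;\si_{(n,a)}\om)\le\mu(z)+\de T\quad\text{for all }a\in\Z^d\cap B_{T/\de},\ z\in B_{T/\de}.
\]
Take $R$ and $n$ from Lemma \ref{lem-spreading}(ii). By comparison and \eqref{tau-behind}, for such $a$ and $z$ and large $T$, every solution with $u(0,\cdot)\ge\theta_1\chi_{B_R(a)}$ satisfies
\begin{equation}\label{lower}
u(t,a+z)\ge1-Ce^{-\beta\de T},\quad t\ge\mu(z)+3\de T.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-shape}]
It is enough to consider rational $\eta$. The first limit follows from \eqref{lower} with $a=0$, $T=\lceil t\rceil$ and small $\de$.

At each point $x\ne0$ where $\mu$ is differentiable, $\mu(x)=x\cdot e/h(e)$ for a regular $e$. These points are dense. By compactness and homogeneity, there are finitely many regular vectors $e_i$ such that
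\[
\max_i\frac{x\cdot e_i}{h(e_i)}\ge1+\frac\eta2\quad\text{whenever }\mu(x)\ge1+\eta.
\]
For each $i$, the initial datum is at most $\phi_{\la_0}((x-a)\cdot e_i)$ for some $a\in\Z^d$. By Theorem \ref{thm-decay}, the speed $(1+\eta/4)h(e_i)$ is admissible. Apply the Borel--Cantelli lemma along integer $T$, for all $a\in\Z^d$. Almost surely, we get $u(t,x)\le e^{-ct}$ for large $t$ whenever $x\notin(1+\eta)t\cW$ and $|x|\le t^2/2$. For $|x|\ge t^2/2$, \eqref{linear-bounds} and \eqref{exit} show that $u(t,x)\to0$ uniformly, because the datum has compact support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-homog}]
If $t>\mu_A(x)$, there is $a\in A$ with $\mu(x-a)<t$, and this inequality persists near $(t,x)$. For small $\ep$ we have $B_R([a/\ep])\subset A/\ep$. So the convergence to $1$ follows from \eqref{lower} with $T=\lceil1/\ep\rceil$.

If $A=\{x\cdot e<0\}$ with $e$ regular, then $\mu_A(x)=(x\cdot e)_+/h(e)$ and $u^\ep\le U^{e,\la_0}$. The convergence to $0$ follows from Theorem \ref{thm-decay} and the Borel--Cantelli lemma.

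Now suppose that $\cW$ has no corners. Fix rational $t_0,\eta>0$ and a rational point $x_0$ with
\[
(1+\eta)t_0+5\eta\le\mu_A(x_0).
\]
Let $\nu$ be a mollification of $\mu$ with $|\nu-\mu|\le\eta/2$. It is convex, has bounded Hessian, and satisfies $h(\nabla\nu)\le1$. For large integers $T$, Lemma \ref{lem-barrier} applies with $\la=\la_0$ to
\[
\Phi(t,x)=(1+\eta)(Tt_0-t)+2\eta T-T\nu(x_0-x/T).
\]
Let $u_T$ be the solution with data $\phi_{\la_0}(\Phi(0,x)+\eta T)$. If $T=\lceil1/\ep\rceil$ and $x\in A/\ep$, then $\mu(x_0-x/T)\ge\mu_A(x_0)-C\ep$. Hence $\Phi(0,x)\le-\eta T$ for small $\ep$, and $u^\ep\le u_T$.

Call a warm point $(n,j)$ of $u_T$ with $n_0\le n\le\lceil Tt_0\rceil$ and $\Phi(n,j)\ge0$ a crossing. We claim that a crossing exists with probability $O(T^{-\infty})$. Granting this, almost surely $u_T\le Ce^{-\la_0\Phi}$ up to time $Tt_0$ for all large $T$. Moreover, $\Phi\ge\eta T$ if $t\le Tt_0$ and $\mu(x_0-x/T)\le\eta/2$. The sets $\{0\le t<t_0,\ \mu(x_0-x)<\eta/2\}$ are relatively open and cover $\{0\le t<\mu_A(x)\}$, so the convergence to $0$ follows.

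To prove the claim, let $(n,j)$ be a crossing with minimal $n$. From $\Phi(n,j)\ge0$ we get $|j|\le CT$. The first bound of Lemma \ref{lem-barrier}, applied to $\Phi+\eta T$, gives $n\ge cT$. The second gives $u_T\le Ce^{-\la_0\Phi}$ up to time $n-1$. As $(n,j)$ is warm, it follows that $\Phi(n,j)\le C$.

Put $w=x_0-j/T$ and $p=\nabla\Phi(n,j)=\nabla\nu(w)$. Then $\nu(w)\ge2\eta-C/T$, so by convexity $p\cdot w\ge\nu(w)-\nu(0)\ge\eta$. Since $|w|\le C$, we have $|p|\ge c_1$ for a constant $c_1\in(0,1]$. Set $\la=c_1\la_0$.

Let $\de>0$ be small, put $s=\lfloor\de T\rfloor$, and fix a finite $\de$-net of unit vectors. Choose $e$ in the net with $|e-p/|p||\le\de$. Since $h(p)\le1$, we have $1/|p|\ge h(e)-C\de$. For $|x|\le(K_0+1)s$ and small $\de$,
\begin{align*}
\Phi(n-s,j+x)&\ge(1+\eta)s+p\cdot x-C|x|^2/T\\
&\ge|p|\big(x\cdot e+(1+2\eta/3)h(e)s\big).
\end{align*}
With $z=[(1+\eta/2)h(e)se]$ and $T$ large, this gives $u_T(n-s,j+x)\le\phi_\la((x+z)\cdot e)$ for these $x$. By Corollary \ref{cor-finite-speed},
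\[
u_T(n-n_0,j+x)\le U^{e,\la}(s-n_0,x+z;\si_{(n-s,j-z)}\om)+e^{-s},\quad|x|\le R_0.
\]
The vector $e$ is regular, so $(1+\eta/4)h(e)$ is admissible by Theorem \ref{thm-decay}. Outside an event of probability $O(T^{-\infty})$, the right side is therefore at most $Ce^{-cT}$, and then $(n,j)$ cannot be warm. A union bound over $(n,j)$ and the net proves the claim.
\end{proof}

\appendix

\section{Comparison principles}\label{sec-app}

We collect the standard estimates used above. Let $\Lambda(\ka)$ be the maximum, over unit vectors $e$, of the logarithm of the mean of $e^{\ka e\cdot X_1}$. By (H1), it is finite and is $O(\ka^2)$ as $\ka\to0$. Doob's inequality, applied to each coordinate, gives
\begin{equation}\label{exit}
\bP(X_t^*\ge R)\le2d\exp\big(\Lambda(\ka)t-\ka R/\sqrt d\big),\quad\ka>0.
\end{equation}
Taking $\ka$ small, we find for each $\ep>0$ a constant $c>0$ with
\begin{equation}\label{exit-slow}
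\bP(X_t^*\ge\ep t)\le2de^{-ct},\quad t>0.
\end{equation}
Taking $\ka=1$, we find $K_0\ge1$ with
\begin{equation}\label{exit-fast}
e^{2Ms}\,\bP(X_{2s}^*\ge K_0s)\le e^{-s},\quad s\ge1.
\end{equation}

\begin{prop}\label{prop-comparison}
Let $w\le1$ solve $w_t=\cL w+g$ on $[0,t]\times\R^d$ in the sense of Duhamel's formula, where $w$ and $g$ grow at most exponentially. Let $x\in\R^d$ and $R\in(0,\infty]$, and let $a:[0,t]\to\R$ be bounded and measurable. Suppose that $g(r,x')\le a(r)w(r,x')$ whenever $x'\in B_R(x)$ and $w(r,x')>0$. Then
\[
w(t,x)\le e^{\int_0^ta}\sup_{B_R(x)}w_+(0,\cdot)+e^{\int_0^ta_+}\,\bP(X_t^*\ge R).
\]
\end{prop}

\begin{proof}
Put $Y_r=w(t-r,x+X_r)$. By Duhamel's formula and the Markov property,
\[
Y_r+\int_0^rg(t-r',x+X_{r'})\,dr'
\]
is a martingale, and its paths are right-continuous. Stop at the first $r$ at which $|X_r|\ge R$, or $Y_r\le0$, or $r=t$. Up to that time, $Y_r\exp\big(\int_0^ra(t-r')dr'\big)$ is a submartingale. Optional stopping gives the estimate.
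\end{proof}

Taking $R=\infty$ gives the usual comparison principle. Taking $a=M$ and $R=K_0s$, and using \eqref{exit-fast}, gives the following.

\begin{cor}\label{cor-finite-speed}
Let $s\ge1$ and $0\le t\le2s$. Let $u_1$ and $u_2$ be solutions for two nonlinearities that satisfy {\rm(H2)} and agree on $[0,t]\times B_{K_0s}(x)$. If $u_1(0,\cdot)\le u_2(0,\cdot)$ on $B_{K_0s}(x)$, then $u_1(t,x)\le u_2(t,x)+e^{-s}$.
\end{cor}

\end{document}
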